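\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\G}{\mathcal{G}}
\begin{document}

\title{On geodesically complete models of CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a CAT(0) group that does not act geometrically on any geodesically complete CAT(0) space, even after passing to a subgroup of finite index.
\end{abstract}

\section{Introduction}

A group action is \textit{geometric} if it is isometric, proper and cocompact. A group that acts geometrically on a CAT(0) space is a CAT(0) group, and we call the space a \textit{model} for it; see \cite{BH} for background. A CAT(0) space is \textit{geodesically complete} if each geodesic segment lies in a geodesic line, which for polyhedral complexes amounts to having no free faces. Much of the theory is proved under this hypothesis, including parts of the 2009 structure theory of Caprace-Monod (\cite{CM}), the 2019 local theory of Lytchak-Nagano (\cite{LN}) and Plaut's 2021 criterion for semistability (\cite{Pl}). Whether such results can be brought to bear on all CAT(0) groups depends on a question that we know as folklore: does every CAT(0) group have a geodesically complete model?

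The evidence has been inconclusive. Ontaneda (\cite{On}) in 2005 and Geoghegan-Ontaneda (\cite{GO}) in 2007 established that unbounded models are ``almost'' geodesically complete. In dimension $2$ free faces may be collapsed without harming the curvature condition. In higher dimensions this fails: Bridson (\cite{Br}) in 2001 and Brady-Crisp (\cite{BC}) in 2002 found $2$-dimensional groups that act geometrically on CAT(0) complexes of dimension $3$ but on none of dimension $2$. Their theorems do not exclude geodesically complete models of larger dimension, and we know of no earlier obstruction that does. The answer to the question is negative.

\begin{theorem}
\label{main}There is a compact non-positively curved cube complex of dimension $4$, with fundamental group $G$, such that no subgroup of finite index in $G$ acts geometrically on a geodesically complete CAT(0) space.
\end{theorem}

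The spaces excluded here may have any dimension and need not be polyhedral. Passing to universal covers, we obtain:

\begin{corollary}
There is a compact non-positively curved cube complex, no finite cover of which is homotopy equivalent to a compact non-positively curved polyhedral complex without free faces.
\end{corollary}

We need some notation to state the result behind Theorem \ref{main}. Let $L$ be the graph on $S=\{a,c,a',c',b,b',x,e,v\}$ with the following edges: $a,c,a',c'$ form a $4$-cycle in this order; each of $b,b'$ is joined to $a,c,c',x$; and $v$ is joined to $a,c,a',c',x$. The vertex $e$ is isolated. Let $\theta$ be the permutation $a\mapsto c\mapsto a'\mapsto c'\mapsto a$ of $S$. The group $\Gamma$ is generated by $S$, subject to
\[
s^{7}=1\ \ (s\neq v),\qquad v^{28}=1,\qquad vsv^{-1}=\theta(s)\ \ (s\text{ adjacent to }v),
\]
and $st=ts$ for adjacent $s,t\neq v$. Let $\G$ be the graph on $\Gamma$ in which distinct elements of a coset $g\langle s\rangle$ are joined by an edge with label $s$. In the next section we define a closed group $U\supset\Gamma$ of label-preserving automorphisms of $\G$, by a parity condition.

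\begin{theorem}
\label{U}Let $U'$ be a closed subgroup of finite index in $U$. Then $U'$ has no isometric action on a proper, geodesically complete CAT(0) space $Y$ for which there are a quasi-isometry $\phi:\G\rightarrow Y$ and a constant $K$ with $d(f\phi(g),\phi(fg))\leq K$ for all $f\in U'$ and $g\in\Gamma$.
\end{theorem}

One step resembles an argument in \cite{Pl}. There, local minima of the distance function on a sphere are located by pushing points outward along extended geodesics, which can be done except in a situation that is visible in a link. We push along geodesics to locate maxima of a convex function on the part of $Y$ having dimension at least $3$. In a certain compact convex set, the push can be prevented only by three walls that cross one another, or by one exceptional wall. The shape of $L$ then confines this part of the set to the exceptional wall, while the twist $\theta$ forces it to reach a disjoint wall.

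Forcing a third dimension by means of distances that no tree can realize goes back to \cite{Br}. The group $G$ is an HNN extension along commensurations, as in \cite{LM} and \cite{Hu}. Lemma \ref{comm} is in the spirit of the density theorems of Haglund (\cite{Ha}) and Kubena-Thomas (\cite{KT}), Proposition \ref{dense} is modeled on an argument of Burger-Mozes for trees (\cite{BM}), and Lemma \ref{split} follows the pattern of Monod's splitting theorem (\cite{Mo}).

\begin{example}
The group $\Gamma$ acts on a $3$-dimensional CAT(0) cube complex $X$, described below, which has free faces because the edge $bc$ of $L$ lies in only one triangle. Suppose that $\theta$ is replaced by the identity. Then $X$ is the Davis realization of a right-angled building, and we may collapse all edges in the directions $a$ and $v$. The result is a locally finite CAT(0) square complex on which $U$ still acts. It has no free faces, since $L\setminus\{a,v\}$ has no vertex of degree $1$. So Theorem \ref{U} is false without the twist.
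\end{example}

\begin{remark}
The group $G$ acts on the product of $X$ with a tree, and the proof depends on this product structure. We do not know whether a hyperbolic CAT(0) group can fail to have a geodesically complete model.
\end{remark}

\section{Walls and commensurators}

Let $\Gamma_{0}$ be the graph product of copies of $\mathbb{Z}/7$ over $L\setminus\{v\}$, and let $\Gamma_{1}$ be its subgroup generated by the neighbors of $v$. Then $\Gamma=\Gamma_{0}\ast_{\Gamma_{1}}(\Gamma_{1}\rtimes\langle v\rangle)$. We call elements of $\Gamma$ \textit{chambers} and cosets $g\langle s\rangle$ \textit{panels}. Panels through a chamber whose labels are pairwise adjacent in $L$ span a \textit{prism}, that is, a product of complete graphs; a single chamber counts as a prism. The graph $\G$ is a tree of pieces of two kinds, the Cayley graph of $\Gamma_{0}$ and the product of the Cayley graph of $\Gamma_{1}$ with a complete graph, glued along copies of the Cayley graph of $\Gamma_{1}$.

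Let $X$ be the cube complex whose vertices are the prisms and whose cubes are the intervals in the poset of prisms. It is the corresponding tree of Davis realizations of right-angled buildings, glued along convex subcomplexes, so it is CAT(0) (\cite{Da}; \cite{BH}, II.11). It is locally finite of dimension $3$, label-preserving automorphisms of $\G$ act on it, and $\Gamma$ acts geometrically.

Cayley graphs of graph products are quasi-median, with gated parabolic subgroups, and quasi-median graphs are closed under products and gated amalgams (\cite{Ge}, \cite{BMW}). So $\G$ is quasi-median, and we may use the following standard facts (\cite{Ge}, Section 2, where walls and sides are called hyperplanes and sectors).

\begin{enumerate}
\item[(W1)] A \textit{wall} is a class of panels under the equivalence generated by being parallel in a prism. Deleting its edges cuts $\G$ into \textit{sides}, one for each chamber of any one of its panels. The distance between two chambers is the number of walls separating them. The union of the panels of a wall is gated; in particular it is connected and contains every panel in which it has two chambers.

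\item[(W2)] Two walls \textit{cross} if they have panels spanning a prism. The walls $w(g,s)$ and $w(g,t)$ containing $g\langle s\rangle$ and $g\langle t\rangle$ cross if and only if $s,t$ are adjacent in $L$. If distinct walls $w,w'$ do not cross, then $w'$ lies in one side $\sigma$ of $w$, $w$ lies in one side $\sigma'$ of $w'$, and $\G\setminus\sigma\subset\sigma'$.

\item[(W3)] Call a finite gated subgraph $A$ a \textit{block}. A wall \textit{cuts} $A$ if it separates two chambers of $A$. It \textit{bounds} $A$ if it does not cut $A$ but has a panel meeting $A$; its side containing $A$ is then \textit{inner} and the others are \textit{outer}. If $u$ bounds $A$, then adding to $A$ the panels of $u$ that meet it gives a block $A^{u}$, which is cut by $u$ and by the walls that cut $A$. A block is reached from any block inside it by finitely many such steps. The smallest block $[g,h]$ containing $g$ and $h$ is cut by exactly the walls that separate $g$ from $h$. A wall that is disjoint from $A$ lies in an outer side of some wall bounding $A$.
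\end{enumerate}

Let $w=w(g,s)$. Right multiplication by $s$ on a panel of $w$ induces a cyclic permutation $\rho_{w}$ of the sides of $w$, which does not depend on the panel. If $s\neq v$ we call $w$ \textit{plain} and put $r_{w}=gsg^{-1}$. If $s=v$ we put $r_{w}=gv^{4}g^{-1}$. By the relations, $r_{w}$ depends only on $w$. It has order $7$, preserves each panel of $w$, moves every side of $w$, and preserves every side of each wall crossing $w$. Together with (W2), this shows that $r_{w}$ determines $w$. If two plain walls $w,w'$ cross then $r_{w}$ and $r_{w'}$ commute.

An orbit of $r_{w}$ on the sides of $w$ is called a \textit{fan}. Each fan has seven sides. A plain wall has one fan and the other walls have four. The four fans are distinguished by the labels that the crossing walls carry in them. Hence a label-preserving automorphism takes fans to fans, and if it fixes a chamber in a panel of $w$ then it preserves each fan of $w$. Since $7$ is odd, the cyclic order given by $r_{w}$ orients each fan, that is, it specifies an ordering up to even permutations. We define $U$ to be the group of label-preserving automorphisms of $\G$ that preserve the orientations of fans. It is locally compact in the topology of pointwise convergence, and contains $\Gamma$.

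Let $\pi$ be a permutation of the sides of $w$ that preserves each fan and is even on it. Then $\pi$ is realized by an element of $U$: on a side $\sigma$ apply the power of $r_{w}$ that takes $\sigma$ to $\pi(\sigma)$. These elements form a finite group $R_{w}$, isomorphic to $\mathrm{Alt}(7)$ or $\mathrm{Alt}(7)^{4}$, which we identify with the group of such permutations. Note that $r_{w}\in R_{w}$ and that \textit{an element of $R_{w}$ is the identity on each side that it preserves}. If two plain walls $w,w'$ cross then $R_{w}$ and $R_{w'}$ commute.

\begin{lemma}
\label{index}A closed subgroup $U'$ of finite index in $U$ contains every $R_{w}$.
\end{lemma}

\begin{proof}
The normal core of $U'$ is open, so for some $n$ it contains the pointwise stabilizer of every ball of radius $n$. Each side $\sigma$ of $w$ contains such a ball, far behind a panel with label $e$. Therefore $U'$ contains the stabilizer of $\sigma$ in $R_{w}$. These stabilizers generate $R_{w}$.
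\end{proof}

\begin{lemma}
\label{sep}The group $\Gamma$ is residually finite. Given distinct walls $u,u_{1},\dots,u_{m}$, there is a normal subgroup $N$ of finite index such that no $u_{i}$ lies in $Nu$, and every element of $N$ that preserves $u$ preserves each of its sides.
\end{lemma}

\begin{proof}
The kernel of $\Gamma\rightarrow\langle v\rangle$ is an amalgam of $28$ conjugates of $\Gamma_{0}$ over $\Gamma_{1}$. This is again a graph product of finite groups, so it is residually finite (\cite{Gr}). If $r_{u}$ and $r_{u_{i}}$ have different images in $\Gamma/N$ then $u_{i}\notin Nu$, which gives the first property of $N$.

For the second, take $N$ inside the kernel of the obvious map from $\Gamma$ to $(\mathbb{Z}/7)^{S\setminus\{v\}}\rtimes\langle v\rangle$, where $v$ acts through $\theta$. This map assigns nine coordinates to each chamber. Exactly one coordinate varies on a panel, it depends only on the wall of the panel, and it distinguishes the chambers of the panel. Crossing walls have different coordinates. So on the union of the panels of $u$, the coordinate of $u$ determines the side. Elements of $N$ do not change coordinates.
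\end{proof}

\begin{lemma}
\label{comm}Let $u$ bound a block $A$ and let $\pi\in R_{u}$ preserve the inner side. There is some $\lambda\in U$ that commensurates $\Gamma$, fixes $A$ pointwise, permutes the sides of $u$ as $\pi$ does, and preserves each side of every other wall that bounds $A$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{sep} to $u$ and the other walls that cut or bound $A$. For $n\in N$ put $\rho'_{nu}=n\pi\rho_{u}\pi^{-1}n^{-1}$, which is well defined by the choice of $N$. For walls $w\notin Nu$ put $\rho'_{w}=\rho_{w}$. Let $g\ast s$ be the chamber of $g\langle s\rangle$ whose side follows that of $g$ under $\rho'_{w(g,s)}$.

This defines a right action of $\Gamma$. Indeed each defining relation is checked in one prism, where crossing one wall does not change the side of another. For the relations $vsv^{-1}=\theta(s)$ we also use that $g\ast v=gv^{i}$ with $i\equiv1\pmod4$, which holds because $\pi$ preserves fans.

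Choose $g_{0}\in A$ and set $\lambda(g_{0}\gamma)=g_{0}\ast\gamma$. Then $\lambda$ preserves labels, is bijective on each prism and is bijective on the set of prisms through each chamber. So it induces a covering map $X\rightarrow X$, and is therefore an automorphism. It carries $\rho$ to $\rho'$, and $\pi$ is even on fans, so $\lambda\in U$. Since $N$ preserves $\rho'$, the group $\lambda^{-1}N\lambda$ commutes with right multiplication and so lies in $\Gamma$. It has finitely many orbits of chambers, hence finite index. The remaining assertions hold because $\rho'=\rho$ on all walls other than $u$ that cut or bound $A$.
\end{proof}

\begin{proposition}
\label{dense}There is a finitely generated dense subgroup $\Lambda$ of $U$ that contains and commensurates $\Gamma$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be generated by $\Gamma$ and by one element $\lambda$ from Lemma \ref{comm} for each triple $(A,u,\pi)$ in which $A$ is the chamber $1$ or a panel through it. For a block $A$, let $\Lambda_{A}$ be its pointwise stabilizer in $\Lambda$. If $F$ is a fan of a wall that bounds $A$, then $\Lambda_{A}$ permutes the six or seven outer sides in $F$ evenly. We thus have a homomorphism $\alpha_{F}$ from $\Lambda_{A}$ to a non-abelian simple alternating group. Consider the following statement.
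\begin{quote}
$Q(A)$: the map $(\alpha_{F})_{F}$ takes $\Lambda_{A}$ onto the product of these groups.
\end{quote}
We prove $Q(A)$ by induction on the number of walls cutting $A$. For chambers and panels it follows from the choice of $\Lambda$, so suppose that at least two walls cut $A$. A subgroup of a finite product of finite perfect groups is the whole product if it maps onto each pair of factors (\cite{Ri}, Lemma 5.2.2). So consider two distinct fans $F,F'$, whose walls have panels through $g,h\in A$, respectively.

Suppose first that $g,h$ can be chosen with $[g,h]\neq A$. Then $A=B^{u}$ for some block $B$ containing $g$ and $h$. The walls of $F$ and $F'$ bound $B$ and are different from $u$. By $Q(B)$ there are elements of $\Lambda_{B}$ that act as we please on $F$ and $F'$ and preserve all sides of $u$. Such elements fix $A$. So $(\alpha_{F},\alpha_{F'})$ is onto in this case. The same argument with $g=h$ shows that every single $\alpha_{F}$ is onto.

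Now suppose that $(\alpha_{F},\alpha_{F'})$ is not onto. The targets are simple, so Goursat's lemma gives $\ker\alpha_{F}=\ker\alpha_{F'}$. By the first case $[g,h]=A$. Let $g_{1}$ be the chamber following $g$ on a geodesic to $h$, let $u$ be the wall between $g$ and $g_{1}$, and let $B=[g_{1},h]$. Then $A=B^{u}$, and by $Q(B)$ there is some $k\in\Lambda_{B}$ with $kg\neq g$. This $k$ preserves $A$, normalizes $\Lambda_{A}$ and preserves $F'$. Hence
\[
\ker\alpha_{kF}=k(\ker\alpha_{F})k^{-1}=k(\ker\alpha_{F'})k^{-1}=\ker\alpha_{F'}=\ker\alpha_{F}\text{.}
\]
Since $[g,kg]$ is a panel, and so is not $A$, the first case forces $kF=F$. Then the wall of $F$ has panels through both $g$ and $kg$, and so by (W1) it has one through $g_{1}$. As $[g_{1},h]\neq A$, the first case applies to $F$ and $F'$ after all, a contradiction. This proves $Q(A)$.

Finally let $f\in U$. Some element of $\Gamma$ agrees with $f$ at $1$. If $\lambda\in\Lambda$ agrees with $f$ on a block $A$ and $u$ bounds $A$, then $\lambda^{-1}f$ permutes the outer sides in each fan of $u$ evenly. By $Q(A)$ we may correct $\lambda$ so that it agrees with $f$ on $A^{u}$. Blocks exhaust $\G$, so $f$ is in the closure of $\Lambda$.
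\end{proof}

\section{Geodesically complete models}

We will use two familiar consequences of geodesic completeness. A convex function on a geodesically complete CAT(0) space is constant if it is bounded. Therefore an isometry of bounded displacement is a Clifford translation, and if it is non-trivial then the space splits off a line (\cite{BH}, II.6.15). Since $e$ is isolated in $L$, the group $\Gamma$ has infinitely many ends, so no model for a subgroup of finite index splits off a line.

Until the end of the proof of Theorem \ref{U}, assume that $U'$, $Y$, $\phi$ and $K$ are as in that theorem. We may assume that each point of $Y$ is within $K$ of the image of $\phi$. By Lemma \ref{index} each $R_{w}$ acts on $Y$. Let $Y_{w}$ be its fixed set, and for a side $\sigma$ of $w$ let $Y_{w,\sigma}$ be the fixed set of the stabilizer of $\sigma$ in $R_{w}$. These sets are non-empty, closed and convex.

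\begin{lemma}
\label{sides}For each wall $w$ the sets $Y_{w,\sigma}$ cover $Y$, and any two of them intersect in $Y_{w}$.
\end{lemma}

\begin{proof}
We first show that two $3$-cycles $\pi,\pi'\in R_{w}$ with disjoint supports cannot both move a point $y$. Every chamber is fixed by one of them, so the minimum of their displacement functions is bounded on $Y$. If both moved $y$, we could extend the geodesic from a point of $Y_{w}$ through $y$ to a ray, and by convexity both displacements would tend to infinity along it.

If $y\notin Y_{w}$, then $y$ is moved by a $3$-cycle in some fan $F$. So $y$ is fixed by all $3$-cycles in the other fans, and by those on the remaining four sides in $F$. Let $B\subset F$ be maximal among the sets containing these four sides for which $\mathrm{Alt}(B)$ fixes $y$. Suppose that $F\setminus B$ had two elements. We could complete them to disjoint triples using elements of $B$, and a $3$-cycle on one of the triples would fix $y$, contradicting maximality. So $F\setminus B$ is a single side $\sigma$, and $y\in Y_{w,\sigma}$. The last assertion holds because the stabilizers of two different sides generate $R_{w}$.
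\end{proof}

\begin{lemma}
\label{disjoint}If the walls $w\neq w'$ do not cross and $w'$ lies in the side $\sigma$ of $w$, then $Y_{w'}\subset Y_{w,\sigma}\setminus Y_{w}$.
\end{lemma}

\begin{proof}
Let $\sigma'$ be the side of $w'$ containing $w$. Suppose that $\pi\in R_{w}$ moves $\sigma$, and choose $\pi'\in R_{w'}$ that moves $\sigma'$. By (W2), $\pi\pi'(\sigma')\subset\G\setminus\sigma\subset\sigma'$. So a chamber in $\sigma\cap\sigma'$ has an infinite orbit under $\pi\pi'$, and $\pi\pi'$ fixes no point of $Y$. Hence $\pi$ fixes no point of $Y_{w'}$. Now apply Lemma \ref{sides}.
\end{proof}

For a chamber $g$, let $A=g\langle a\rangle$ and write $Y_{s}$ for $Y_{w(g,s)}$. The walls bounding $A$ are the five walls $w(g,s)$ with $s\in\{b,b',c,c',v\}$, which cross $w(g,a)$, and the walls $w(ga^{i},s)$ with $s\in\{a',x,e\}$. Two walls of the latter kind with different $i$ are separated by $w(g,a)$. It follows from (W2) that whenever two plain walls bounding $A$ cross, one has its label in $\{b,b',a'\}$ and the other in $\{c,c',x\}$. Therefore
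\begin{equation}
\text{no three plain walls bounding }A\text{ cross pairwise.}\label{three}
\end{equation}
For a wall $u$ bounding $A$, let $Y_{u}^{+}$ be the set $Y_{u,\sigma}$ for the inner side $\sigma$, and let $D$ be the intersection of all these $Y_{u}^{+}$.

\begin{lemma}
\label{compact}The convex set $D$ is compact.
\end{lemma}

\begin{proof}
Let $m$ be the number of walls bounding $A$. Let $y\in D$ be within $K$ of $\phi(h)$, and let $n=d(h,A)$. By (W3) there is a wall $u$ bounding $A$, with $h$ in an outer side $\tau$, such that at least $\frac{n}{m}-1$ of the walls separating $h$ from $A$ lie in $\tau$. Choose $\pi\in R_{u}$ that preserves the inner side and moves $\tau$. These walls separate $h$ from $\pi h$. On the other hand $\pi y=y$, so $d(\phi(h),\phi(\pi h))\leq3K$. This bounds $n$.
\end{proof}

Let $Z$ be the support of the $3$-dimensional Hausdorff measure $\mathcal{H}^{3}$ on $Y$. We need the following consequence of Theorems 1.1--1.3 in \cite{LN}: every neighborhood of a point of $Z$ contains a non-empty open set in which, for some $n\geq3$, the points with tangent cone $\mathbb{R}^{n}$ are dense.

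\begin{proposition}
\label{push}Every point of $Z\cap D$ that is not in $Y_{v}$ is the midpoint of two distinct points of $Z\cap D$. Consequently $Z\cap D\subset Y_{v}$.
\end{proposition}

\begin{proof}
Let $z\in(Z\cap D)\setminus Y_{v}$, and let $\mathcal{W}$ be the set of walls $u$ bounding $A$ with $z\in Y_{u}$. These walls are plain, and they cross pairwise by Lemma \ref{disjoint}. By (\ref{three}) there are at most two of them. The group $R=\prod_{u\in\mathcal{W}}R_{u}$ fixes $z$. Choose $\delta>0$ so that $B(z,3\delta)$ misses $Y_{u}$ for all other walls $u$ bounding $A$. By Lemma \ref{sides} this ball lies in $Y_{u}^{+}$ for each of them. For $u\in\mathcal{W}$, the group $R_{u}$ is transitive on the sides of $u$ and commutes with the other factor of $R$. So each point of the ball has an $R$-translate in $D$.

The frontiers of the sets $Y_{u}$, $u\in\mathcal{W}$, are closed, nowhere dense and $R$-invariant. We may therefore choose $y\in D\cap B(z,\delta)$, as close to $z$ as we like, that lies on none of these frontiers and has tangent cone $\mathbb{R}^{n}$ with $n\geq3$. For $u\in\mathcal{W}$ with $y\notin Y_{u}$, let $C_{u}\subset S^{n-1}$ be the set of initial directions of those geodesics of length $\delta$ from $y$ that meet $Y_{u}$. This set is closed. It contains no antipodal pair, because two geodesics in opposite directions form a geodesic through $y$ and $Y_{u}$ is convex. For each non-empty $C_{u}$ consider the odd function
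\[
\xi\longmapsto d(\xi,C_{u})-d(-\xi,C_{u})
\]
on $S^{n-1}$. There are at most two of these functions, so by the Borsuk-Ulam theorem they have a common zero $\xi$. Neither $\xi$ nor $-\xi$ lies in any $C_{u}$.

Let $\eta$ be a direction close to $\xi$ or to $-\xi$. By geodesic completeness there is a geodesic of length $\delta$ from $y$ in the direction $\eta$. We claim that it may be chosen in $D$. If $u\in\mathcal{W}$ and $y\notin Y_{u}$, the geodesic misses $Y_{u}$ and so stays in $Y_{u}^{+}$. If $y\in Y_{u}$, the geodesic lies in a single $Y_{u,\sigma}$ by convexity, and an element of $R_{u}$ moves it into $Y_{u}^{+}$. This element fixes a neighborhood of $y$, since $y$ is not on the frontier of $Y_{u}$, so it does not change $\eta$. It also preserves $Y_{u'}^{+}$ for the other wall $u'\in\mathcal{W}$, if there is one. The claim follows.

Now let $O$ be any neighborhood of $\delta\xi$ in $\mathbb{R}^{n}$. The $1$-Lipschitz map $\log_{y}$ takes $D\cap\log_{y}^{-1}(O)$ onto a set with non-empty interior. So $D\cap\log_{y}^{-1}(O)$ has positive $\mathcal{H}^{3}$-measure and meets $Z$. By compactness there is a point $y_{+}\in Z\cap D$ with $\log_{y}y_{+}=\delta\xi$, and likewise a point $y_{-}$ for $-\delta\xi$. Then $d(y_{-},y_{+})=2\delta$ and $y$ is their midpoint. Letting $y\rightarrow z$ proves the first statement.

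If the convex function $d(\cdot,Y_{v})$ had a positive maximum on the compact set $Z\cap D$, choose among the points attaining it one that is farthest from some fixed point of $Y$. It is the midpoint of two distinct points of $Z\cap D$. By convexity both of them attain the maximum, and by the CAT(0) inequality one of them is farther from the fixed point. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{U}]
We have $w(v^{i},x)=w(1,x)$ and $w(v^{i},s)=w(1,\theta^{i}(s))$ for $s\in\{a,c,a',c'\}$. So any of the four walls $w(1,a),w(1,c),w(1,a'),w(1,c')$ can be made to play the role of $w(g,a)$ by choosing $g$ among the powers of $v$. Make this choice so that
\begin{equation}
d(Y_{x},Y_{a})\geq d(Y_{x},Y_{c})\quad\text{and}\quad d(Y_{x},Y_{a})\geq d(Y_{x},Y_{c'})\text{.}\label{max}
\end{equation}
By Lemma \ref{disjoint}, $Y_{b}\cap Y_{v}=\emptyset$. We will contradict Proposition \ref{push} by finding a point of $Z\cap D$ in $Y_{b}$.

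The group $\Gamma\cap U'$ acts geometrically on $Y$ and permutes the sets $Y_{w}$. Only finitely many of these sets meet a given ball, because $r_{w}$ fixes $Y_{w}$ and determines $w$. So the distance $\ell$ between the disjoint sets $Y_{b}$ and $Y_{b'}$ is attained and positive. Let $P\subset Y_{b}$ be the closed convex set of points at distance $\ell$ from $Y_{b'}$. By the Sandwich Lemma (\cite{BH}, II.2.12), $Y$ contains an isometric copy of $P\times[0,\ell]$ with $P\times\{0\}=P$.

For $s\in\{a,c,c',x\}$ the group $R_{w(g,s)}$ commutes with $R_{w(g,b)}$ and $R_{w(g,b')}$, so it preserves $P$. Hence the nearest point projection to $P$ maps $Y_{s}$ into $P\cap Y_{s}$. Moreover $P$ meets $Y_{a}\cap Y_{c}$ and $Y_{a}\cap Y_{c'}$, since these are the fixed sets of finite groups preserving $P$.

For $s\in\{c,c',x\}$ we also have $P\cap Y_{s}\subset D$. In fact, let $u$ be a wall bounding $A$ other than $w(g,b)$ and $w(g,s)$. It fails to cross one of these two walls, by (\ref{three}) and because $v$ is not adjacent to $b$. That wall lies in the inner side of $u$, and Lemma \ref{disjoint} gives $Y_{b}\cap Y_{s}\subset Y_{u}^{+}$.

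Put $E=P\cap D$ and $E_{s}=E\cap Y_{s}$. These are compact convex sets, $E_{a}$ meets both $E_{c}$ and $E_{c'}$, and $E_{c}\cap E_{c'}=E_{x}\cap E_{a}=\emptyset$. Since the projection to $P$ is $1$-Lipschitz,
\[
d(E_{x},E_{c})=d(Y_{x},Y_{c})\quad\text{and}\quad d(E_{x},E_{c'})=d(Y_{x},Y_{c'})\text{.}
\]
Suppose that $E$ is an $\mathbb{R}$-tree, and let $m$ be the midpoint of the shortest segment from $E_{c}$ to $E_{c'}$. Then $m\in E_{a}$, so $m\notin E_{x}$, and $m$ separates $E_{x}$ from at least one of $E_{c},E_{c'}$, say from $E_{c}$. Then
\[
d(Y_{x},Y_{c})=d(E_{x},m)+d(m,E_{c})>d(E_{x},m)\geq d(Y_{x},Y_{a})\text{,}
\]
contrary to (\ref{max}).

So $E$ is not an $\mathbb{R}$-tree and contains a simple closed curve. A compact metric space of dimension at most $1$ retracts onto any simple closed curve in it, whereas $E$ is contractible. Therefore $\dim E\geq2$ and $\mathcal{H}^{2}(E)>0$. Choose $p\in E$ all of whose neighborhoods in $E$ have positive $\mathcal{H}^{2}$-measure. All neighborhoods of $p$ in $E\times[0,\ell]$ have positive $\mathcal{H}^{3}$-measure. So $p\in Z\cap D\cap Y_{b}$, as required.
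\end{proof}

We now define $G$. By Lemma \ref{sep} and the fact that $\Gamma$ has finitely many conjugacy classes of finite subgroups, there is a torsion-free subgroup $\Delta$ of finite index in $\Gamma$. Let $\lambda_{1},\dots,\lambda_{k}$ generate the group $\Lambda$ of Proposition \ref{dense}, with $\lambda_{1}=\lambda_{2}=1$, and put
\[
G=\left\langle \Delta,t_{1},\dots,t_{k}\;\middle|\;t_{i}\gamma t_{i}^{-1}=\lambda_{i}\gamma\lambda_{i}^{-1}\text{ for }\gamma\in\Delta\cap\lambda_{i}^{-1}\Delta\lambda_{i}\right\rangle \text{.}
\]
The Bass-Serre tree $T$ of $G$ is locally finite, and $G$ commensurates $\Delta$. Sending $t_{i}$ to $\lambda_{i}$ gives a surjection $G\rightarrow\Lambda$ that is the identity on $\Delta$.

\begin{lemma}
\label{split}Suppose that a subgroup $G'$ of finite index in $G$ acts geometrically on a geodesically complete CAT(0) space $M$. Then its image $\Lambda'$ in $\Lambda$ acts by isometries on a proper, geodesically complete CAT(0) space $Y$, on which $\Delta'=\Delta\cap G'$ acts geometrically.
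\end{lemma}

\begin{proof}
Choose non-trivial powers $\tau_{1},\tau_{2}\in G'$ of $t_{1},t_{2}$. Their axes in $T$ meet only at the base vertex, so their common centralizer in $G'$ is $\Delta'$. For large $r$ the set of $p\in M$ with $d(p,\tau_{i}p)\leq r$ for $i=1,2$ is non-empty, closed and convex. The centralizer acts cocompactly on it, as in \cite{Ru}: if $p=hq$ with $h\in G'$ and $q$ in a fixed compact set, then there are finitely many possibilities for the pair $(h^{-1}\tau_{1}h,h^{-1}\tau_{2}h)$. So this set contains a minimal non-empty closed convex $\Delta'$-invariant subset $Y$.

Let $\mathcal{C}$ be the family of closed convex subsets of $M$ that are invariant, cocompact and minimal under some subgroup of finite index in $\Delta'$. It contains $Y$ and is preserved by $G'$. If $C\in\mathcal{C}$, then every continuous convex function $f\geq0$ on $C$ that is invariant under a subgroup of finite index is constant. Indeed, the sum of the squares of finitely many translates of $f$ is invariant under a group for which $C$ is minimal, and so is constant. Hence $f^{2}$ is affine along geodesics. Then $f$ is concave as well as convex, and this forces $f$ to be constant.

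It follows that $C$ is minimal under every subgroup of finite index that preserves it. It also follows that for $C,C'\in\mathcal{C}$ the distance to either set is constant on the other. By the Sandwich Lemma their convex hull is $C\times[0,d(C,C')]$, and all the parallel copies of $C$ in it belong to $\mathcal{C}$. An isometry of $C$ that commutes with a subgroup of finite index has constant displacement, so it is trivial because $C$ does not split off a line. In particular the composition of the nearest point projections around three members of $\mathcal{C}$ is the identity. Therefore the union of $\mathcal{C}$ is convex and is a product whose fibers are the members of $\mathcal{C}$.

The distance to this union is a bounded convex function on $M$, so the union is dense. Thus $M=Y\times M'$, the splitting is preserved by $G'$, and $Y$ is geodesically complete. An element of the kernel of $G'\rightarrow\Lambda'$ commutes with a subgroup of finite index in $\Delta'$, so it acts trivially on $Y$.
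\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ acts on $X$ through $\Lambda$. The vertex stabilizers of $T$ are conjugates of $\Delta$, which acts freely and cocompactly on $X$. So $G$ acts freely and cocompactly on the $4$-dimensional CAT(0) cube complex $X\times T$, and the quotient is the required complex.

Suppose that a subgroup $G'$ of finite index has a geodesically complete model, and take $\Lambda'$, $\Delta'$ and $Y$ from Lemma \ref{split}. By Proposition \ref{dense}, the closure $U'$ of $\Lambda'$ has finite index in $U$. Let $\phi:\G\rightarrow Y$ be a $\Delta'$-equivariant quasi-isometry with quasi-inverse $\overline{\phi}$. For $\lambda\in\Lambda'$ the maps $\lambda\phi$ and $\phi\lambda$ are equivariant in the same way under a subgroup of finite index in $\Delta'$, so they are at finite distance from one another.

This distance is bounded independently of $\lambda$. To see this, note that $\psi=\overline{\phi}\lambda^{-1}\phi\lambda$ is a quasi-isometry of $\G$, with constants independent of $\lambda$, at finite distance from the identity. Let $h$ be any chamber. The panel $h\langle e\rangle$ is a wall by itself. Take three geodesic rays from it into three different sides. Each pair of rays forms a line whose image under $\psi$ runs from one side to another, so the line has a point that $\psi$ maps uniformly close to $h$. The three points obtained in this way are uniformly close to one another, and they do not all lie on one ray. Hence they are uniformly close to $h$, and so is $\psi(h)$.

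We thus have a constant $K$ with $d(\lambda\phi(h),\phi(\lambda h))\leq K$ for all $\lambda\in\Lambda'$ and $h\in\Gamma$. If $\lambda_{n}\in\Lambda'$ converge to $f\in U'$, then a subsequence converges on the proper space $Y$ to an isometry $\widehat{f}$ with $d(\widehat{f}\phi(h),\phi(fh))\leq K$ for all $h$. Since $Y$ has no non-trivial isometry of bounded displacement, $\widehat{f}$ is the only isometry for which this quantity is bounded. So $f\mapsto\widehat{f}$ is an action of $U'$ on $Y$, which contradicts Theorem \ref{U}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMW} H.-J. Bandelt, H. M. Mulder and E. Wilkeit, Quasi-median graphs and algebras, J. Graph Theory 18 (1994).
\bibitem{BC} N. Brady and J. Crisp, Two-dimensional Artin groups with CAT(0) dimension three, Geom. Dedicata 94 (2002).
\bibitem{Br} M. Bridson, Length functions, curvature and the dimension of discrete groups, Math. Res. Lett. 8 (2001).
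\bibitem{BH} M. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{BM} M. Burger and S. Mozes, Groups acting on trees: from local to global structure, Publ. Math. IH\'{E}S 92 (2000).
\bibitem{CM} P.-E. Caprace and N. Monod, Isometry groups of non-positively curved spaces: structure theory, J. Topol. 2 (2009).
\bibitem{Da} M. Davis, Buildings are CAT(0), in \textit{Geometry and cohomology in group theory}, Cambridge Univ. Press, 1998.
\bibitem{Ge} A. Genevois, Cubical-like geometry of quasi-median graphs and applications to geometric group theory, arXiv:1712.01618.
\bibitem{GO} R. Geoghegan and P. Ontaneda, Boundaries of cocompact proper CAT(0) spaces, Topology 46 (2007).
\bibitem{Gr} E. Green, \textit{Graph products of groups}, thesis, University of Leeds, 1990.
\bibitem{Ha} F. Haglund, Finite index subgroups of graph products, Geom. Dedicata 135 (2008).
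\bibitem{Hu} S. Hughes, Graphs and complexes of lattices, arXiv:2104.13728.
\bibitem{KT} A. Kubena and A. Thomas, Density of commensurators for uniform lattices of right-angled buildings, J. Group Theory 15 (2012).
\bibitem{LM} I. Leary and A. Minasyan, Commensurating HNN extensions: nonpositive curvature and biautomaticity, Geom. Topol. 25 (2021).
\bibitem{LN} A. Lytchak and K. Nagano, Geodesically complete spaces with an upper curvature bound, Geom. Funct. Anal. 29 (2019).
\bibitem{Mo} N. Monod, Superrigidity for irreducible lattices and geometric splitting, J. Amer. Math. Soc. 19 (2006).
\bibitem{On} P. Ontaneda, Cocompact CAT(0) spaces are almost geodesically complete, Topology 44 (2005).
\bibitem{Pl} C. Plaut, On boundaries of geodesically complete CAT(0) spaces, arXiv:2102.00260.
\bibitem{Ri} K. Ribet, Galois action on division points of abelian varieties with real multiplications, Amer. J. Math. 98 (1976).
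\bibitem{Ru} K. Ruane, Dynamics of the action of a CAT(0) group on the boundary, Geom. Dedicata 84 (2001).
\end{thebibliography}

\end{document}
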